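\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}\newcommand{\cW}{\mathcal W}\newcommand{\cV}{\mathcal V}\newcommand{\cR}{\mathcal R}\newcommand{\cL}{\mathcal L}\newcommand{\cG}{\mathcal G}\newcommand{\cE}{\mathcal E}\newcommand{\cD}{\mathcal D}
\newcommand{\n}{\nabla}\newcommand{\lam}{\lambda}\newcommand{\ka}{\kappa}\newcommand{\lan}{\langle}\newcommand{\ran}{\rangle}
\newcommand{\km}{\kappa_{\rm mic}}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\av}{av}\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Ran}{Ran}
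\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[The Poisson--Boltzmann equation from the many-body problem]{The Poisson--Boltzmann equation from the many-body Coulomb Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the nonlinear Poisson--Boltzmann equation from the Gibbs state of lattice electrons with unscreened Coulomb interaction, for a class of three-dimensional insulators with electron--hole symmetry. No mean-field approximation is made. The coupling constant is small but stays fixed in the macroscopic limit, and the permittivity and the carrier density are those of the interacting system.
\end{abstract}

\section{Introduction}

\subsection{The many-body Hamiltonian}
Macroscopic electrostatics describes a semiconductor by a permittivity and a density of mobile carriers, combined in the Poisson--Boltzmann equation. The existing quantum derivations of such laws \cite{CL,ELu,Lev,CS} start from a mean-field equation. In particular, Chenn and Sigal \cite{CS} obtained the linearized Poisson--Boltzmann equation from the reduced Hartree--Fock equation. In this paper we remove both the mean-field approximation and the linearization, for a class of tight-binding crystals.

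Let $\Lambda=(\Z/L\Z)^3$ label the unit cells, each with $q$ orbitals (spin included), and let $c_x$ be the column of fermionic annihilation operators of the cell $x$. Let $h$ be a self-adjoint, translation invariant, finite range operator on $\ell^2(\Z^3;\C^q)$ with symbol $h(k)$. We use the same letter for its periodization. On $\Lambda$, $\n$ is the forward difference gradient, $-\Delta=\n^*\n$, and $\lan f,g\ran=\sum_x f(x)\cdot g(x)$ is the bilinear pairing. The Coulomb operator $v$ equals $(-\Delta)^{-1}$ on functions of mean zero and vanishes on constants. For an external charge $\ka:\Lambda\to\R$ and a coupling constant $\lam>0$, the Hamiltonian on Fock space is
\begin{equation}
H_\ka=\sum_{x,y}c_x^*h(x-y)c_y+\frac\lam2\lan\rho-\ka,v(\rho-\ka)\ran,\qquad \rho_x=c_x^*c_x-\frac q2 .
\end{equation}
We write $H$ for $H_\ka$ at $\ka=0$, and $Q=\sum_x\rho_x$.

\subsection{Electrostatic potential}
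Let $Z(\ka,\mu)=\Tr e^{-\beta(H_\ka-\mu Q)}$ and let $\omega$ be the corresponding Gibbs state. The electrostatic potential is
\begin{equation}\label{pot}
\varphi=\lam v\big(\ka-\omega(\rho)\big).
\end{equation}
The chemical potential $\mu$ is fixed by neutrality,
\begin{equation}\label{neutral}
\omega(Q)=\sum_x\ka(x),
\end{equation}
which has exactly one solution if $|\sum_x\ka(x)|<qL^3/2$.

\subsection{Results}
\textbf{Dielectrics.} We assume that there are $q\times q$ matrices $S$ and $J$, independent of $k$, and a number $m>0$ with the following properties.
\begin{itemize}
\item[{[A1]}] (Electron--hole symmetry) $S$ is unitary and $Sh(k)S^{-1}=-h(k)$.
\item[{[A2]}] (Dielectricity) $J=J^*=J^{-1}$ and $Jh(k)+h(k)J\ge2m$.
\item[{[A3]}] (Band edge) $m\in\sigma(h)$.
\end{itemize}
Then $(-m,m)$ is a spectral gap of $h$, with $q/2$ bands on each side. Let $\mathsf e_a(k)$ and $|a\ran$ be the eigenvalues and eigenvectors of $h(k)$. The polarizability $\chi\ge0$ of the free electrons is the symmetric matrix with
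\begin{equation}\label{chi}
e\cdot\chi e=2\int_{[-\pi,\pi]^3}\sum_{\mathsf e_a>0>\mathsf e_b}\frac{|\lan a|\,e\cdot\n h(k)\,|b\ran|^2}{(\mathsf e_a-\mathsf e_b)^3}\,\frac{dk}{(2\pi)^3}.
\end{equation}

\textbf{Carriers.} Let $L_\beta=\lceil e^{\alpha\beta}\rceil$, where $\alpha=\alpha(h)>0$ is a small constant fixed in Appendix A. A torus of this side is large, but rarely contains a thermal excitation. We define the carrier density as the partition function per cell of one extra electron on it:
\begin{equation}\label{n}
n(\beta)=L_\beta^{-3}\,\Tr_{Q=1}e^{-\beta(H-\inf\sigma(H))},\qquad\text{computed with }L=L_\beta .
\end{equation}

\textbf{Dielectric response.} Let $\T^3=\R^3/\Z^3$. For $g$ on $\T^3$ we put $g_L(x)=g(x/L)$. Conversely, we regard a function on $\Lambda$ as a step function on $\T^3$. Our main result is the following.

\begin{theorem}\label{main}
Assume {\rm[A1]--[A3]}. There is $\lam_0=\lam_0(h)>0$ such that for every $\lam\in(0,\lam_0]$ there is a real symmetric positive definite matrix $\epsilon$ with the following properties.
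\begin{enumerate}
\item Let $\beta,L\to\infty$ in such a way that
\begin{equation}\label{regime}
2\lam\beta\,n(\beta)L^2\to\nu\in(0,\infty).
\end{equation}
Let $\ka\in C^\infty(\T^3;\R)$ be arbitrary, and let $\varphi,\mu$ be given by \eqref{pot}, \eqref{neutral} for the external charge $\km=\ka_L/(\lam\beta L^2)$. Then $\beta(\varphi+\mu)\to u$ in $L^2(\T^3)$, where $u$ is the unique solution of
\begin{equation}\label{PB}
-\n\cdot\epsilon\n u+\nu\sinh u=\ka .
\end{equation}
\item $\epsilon=1+\lam\chi+O(\lam^2)$.
\item With $c,C>0$ depending only on $h$, and for large $\beta$,
\begin{equation}\label{nbounds}
c\beta^{-3}e^{-(m+C\lam)\beta}\le n(\beta)\le Ce^{-m\beta}.
\end{equation}
In particular, every $\nu>0$ occurs in \eqref{regime}.
\end{enumerate}
\end{theorem}

The next statement identifies $\epsilon$ as the permittivity of the interacting ground state.

\begin{theorem}\label{zero}
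Let $h,\lam,\epsilon$ be as above and let $\ka\in C^\infty(\T^3;\R)$ have mean zero. There is $a_0>0$ such that the following holds for any $a_L\in(0,a_0]$. Let $\varphi$ be given by \eqref{pot} for the charge $\km=a_L\ka_L/(\lam L^2)$ and any ground state $\omega$ of $H_{\km}$. Then, as $L\to\infty$, $\varphi/a_L$ converges in $L^2(\T^3)$ to the mean zero solution of $-\n\cdot\epsilon\n u=\ka$.
\end{theorem}

\subsection{Discussion}
1) (Examples) Take $q=2$ and $h(k)=\sigma_1\Re f(k)+\sigma_2\Im f(k)$, where $\sigma_j$ are the Pauli matrices, $f=t_0+\sum_{j=1}^3t_je^{ik_j}$, $t_j>0$, and $m:=t_0-t_1-t_2-t_3>0$. This is the diamond lattice with one strong bond. Assumptions [A1]--[A3] hold with $S=\sigma_3$ and $J=\sigma_1$. Here $\chi>0$, so $\epsilon>1$ for small $\lam$. Another example is the Wilson--Dirac operator with positive mass. The hopping need not be small compared with the gap, and spin can be added by doubling.

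2) (The regime) Condition \eqref{regime} says that the sample size is comparable to the Debye length. The potential is of the order of the temperature, and the total doping is of order $L/\beta$. The source \cite{CS} treats a total charge of order one, for which the response is linear, with $\nu\to\infty$.

3) (Bound and free charge) By \eqref{pot} and \eqref{PB}, $\lam\beta L^2\omega(\rho)$ converges in distributions to $-\n\cdot(\epsilon-1)\n u+\nu\sinh u$. The first term comes from the polarization, and the second is the Boltzmann density of electrons minus that of holes.

4) (Scope) Since $\lam$ is fixed, correlations do not disappear in the limit. They are contained in $\epsilon$ and $n(\beta)$. The proof uses the lattice, the symmetry [A1], the strong form [A2] of the gap condition, and the smallness of $\lam$. Continuum electrons and general insulators are not covered.

\medskip
\textbf{Literature.} In the reduced Hartree--Fock model, Canc\`es and Lewin \cite{CL} derived the permittivity at zero temperature. Their scaling is $a_L\sim1/L$ in Theorem \ref{zero}, and \eqref{chi} is the Adler--Wiser formula discussed there, without local field terms. Kohn--Sham crystals were treated in \cite{ELu}, and small defects at positive temperature in \cite{Lev}. For classical Coulomb gases, Debye screening was proved in \cite{BF} and the mean-field limit in \cite{Ken}. There the dielectric medium is not derived. Renormalization group methods apply to the classical dipole gas \cite{GK} and to Euclidean infrared QED \cite{DH}. The expansions for interacting band insulators in \cite{DS} require a summable interaction. We know of no earlier derivation of \eqref{PB} from a quantum many-body Hamiltonian at fixed coupling.

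\medskip
\textbf{Approach.} After the sine-Gordon transformation, the fermion determinant factors exactly into a dielectric part and a carrier part. The first defines a uniformly convex gradient field measure. The external charge is an imaginary source for this measure, so $Z$ is an oscillatory integral with exponentially large cancellations. We continue the Langevin dynamics of the measure analytically in the source, which moves the integral to its complex saddle point. This gives a sharp upper bound on $|Z|$, and subharmonicity turns it into an asymptotic equality.

Several ingredients are known. Positivity of determinants under electron--hole symmetry is familiar from \cite{Hir}, and dichotomies from indefinite quadratic forms from \cite{Cop}. The Langevin coupling and the homogenization of gradient fields come from \cite{FS,NS,AD}, and the use of singular integrals at small contrast from \cite{CoS}. Complex Langevin equations were proposed in \cite{Par}. In Appendix A we extract spectral information from decay in imaginary time as in \cite{DS}.

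Section 2 sets up the functional integral. Section 3 proves the theorems, given three propositions. These are proved in Section 4, Section 5 and Appendix A.

\section{Functional integral and Langevin dynamics}
Constants $c,C$ depend only on $h$, except in Sections 3.1--3.3 and 5, where they may also depend on $\lam$, $\nu$ and the macroscopic data. We always take $\lam$ small and $L,\beta$ large. We write $\av g=L^{-3}\sum_xg(x)$ and $\hat g(k)=\av(e^{-ikx}g)$, and we let $\cP=\n v\n^*$ be the orthogonal projection onto gradients. The kernel of $v$ is bounded uniformly in $L$. For $g$ of mean zero we have the Sobolev, Poincar\'e and Morrey inequalities
\begin{equation}\label{sob}
\|g\|_{\ell^6}\le C\|\n g\|_{\ell^2},\qquad\|g\|_{\ell^2}\le CL\|\n g\|_{\ell^2},\qquad\|g\|_{\ell^\infty}\le CL^{1/4}\|\n g\|_{\ell^4}.
\end{equation}
We also use the Calder\'on--Zygmund inequality $\|\cP\|_{\ell^4\to\ell^4}\le C$. (By the Marcinkiewicz theorem, $\n(a-\Delta)^{-1}\n^*$ is bounded on $\ell^4(\Z^3)$ uniformly in $a>0$. Periodize and let $a\to0$.)

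\subsection{Time slicing}
Let $\tau=2^{-j}$ and $\beta\in\tau\mathbb N$. A \emph{field} is a function of $X=(x,t)\in\Lambda\times\R$ that is $\beta$-periodic in $t$ and constant on the slices $[l\tau,(l+1)\tau)$. We write $(f,g)=\int_0^\beta\lan f,g\ran dt$ and denote the associated $L^2$ norm by $\|\cdot\|$. Derivatives of functionals are represented by kernels with respect to this pairing.

Let $\phi$ be the centred Gaussian field whose slices are independent with covariance $\lam v/\tau$. Then $\av\phi=0$. Expanding the exponential for one slice gives
\[
\E\exp\Big(-\tau\Big(\sum c^*_xh(x-y)c_y-\mu Q-i\lan\phi,\rho-\ka\ran\Big)\Big)=1-\tau(H_\ka-\mu Q)+O(\tau^{3/2}),
\]
also for complex $\ka,\mu$. Therefore $Z(\ka,\mu)$ is the limit as $\tau\to0$ of
\begin{equation}\label{Z}
\E\big[e^{-i(\ka,\phi)}e^{-\beta\mu qL^3/2}\det(1+e^{\beta\mu}U)\big],
\end{equation}
where $U=U(\beta,0)$ and $U(t,t')$ is the propagator of $\dot\psi=-(h-i\phi(t))\psi$. We denote \eqref{Z} again by $Z(\ka,\mu)$. All estimates below are uniform in small $\tau$. They pass to $H_\ka$ on letting $\tau\to0$ at fixed $L$, with $\beta$ replaced by $\tau\lceil\beta/\tau\rceil$.

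\subsection{The Green function}
In this subsection $\phi$ may be complex, and $h$ may be replaced by $h_\sigma=(1-\sigma)mJ+\sigma h$, $0\le\sigma\le1$, which also satisfies [A2]. No bound on $\Re\phi$ is assumed.

\begin{lemma}\label{green}
Let $\|\Im\phi\|_\infty\le m/2$. Then $U(t+\beta,t)$ has no eigenvalue of modulus one. Let $P_+(t)$ and $P_-(t)$ be its Riesz projections for the inside and the outside of the unit circle. Put $G(t,t')=U(t,t')P_+(t')$ for $t>t'$ and $G(t,t')=-U(t,t')P_-(t')$ for $t\le t'$. For $0\le\theta\le c$ and any real $1$-Lipschitz function $d$ on $\Lambda$,
\[
\|e^{\theta d}G(t,t')e^{-\theta d}\|\le Ce^{-(m-\|\Im\phi\|_\infty-C\theta)|t-t'|}.
\]
\end{lemma}
\begin{proof}
After conjugation the equation is $\dot\psi=-b\psi$ with $b=e^{\theta d}he^{-\theta d}-i\phi$. Since $J$ commutes with $\phi$, we have
\[
\Re(Jb)\ge m':=m-\|\Im\phi\|_\infty-C\theta\ge m/4,\qquad\|\Re b\|\le K=K(h).
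\]
Along a solution, $I=\psi^*J\psi$ obeys $\dot I\le-2m'|\psi|^2$. This excludes eigenvalues of modulus one. Moreover $|\psi(t')|\ge e^{-K|t-t'|}|\psi(t)|$. So a solution that decays at $+\infty$ satisfies
\[
|\psi|^2\ge I\ge2m'\int_t^\infty|\psi|^2\ge\frac{m'}K|\psi|^2,\qquad\dot I\le-2m'I,
\]
and decays at rate $m'$. The same holds backwards in time, with $-I$, for solutions decaying at $-\infty$. Finally, for $\psi=\psi_++\psi_-$ with $\psi_\pm=P_\pm\psi$,
\[
\frac{m'}K(|\psi_+|^2+|\psi_-|^2)\le I(\psi_+)-I(\psi_-)=\Re\,(\psi_+-\psi_-)^*J\psi\le(|\psi_+|+|\psi_-|)|\psi|,
\]
so $\|P_\pm\|\le2K/m'$.
\end{proof}

Thus $G$ is the exponentially decaying kernel of $D^{-1}$, where $D=\partial_t+h-i\phi$ acts on $L^2(\Lambda\times\R;\C^q)$. It is analytic in $\phi$, with derivative $\partial_gG=iGgG$ in the direction $g$. Hence, for $Y$ within a bounded distance of $X$ and $j\le4$,
\begin{equation}\label{der}
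|\partial_{g_1}\cdots\partial_{g_j}G(X,Y)|\le C\prod_{l=1}^j\int e^{-c|X-X'|}|g_l(X')|\,dX'.
\end{equation}
If two systems, possibly with different $L$ and $\beta$, coincide on a box, then for a Lipschitz cutoff $\vartheta$ supported well inside the box,
\begin{equation}\label{geom}
\vartheta\tilde G-G\vartheta=G[D,\vartheta]\tilde G,
\end{equation}
and $[D,\vartheta]$ does not involve $\phi$.

\subsection{Splitting of the determinant}
The rank of $P_\pm$ is constant in $(\sigma,\phi)$, hence equal to $qL^3/2$. Put $U_+=UP_+(0)=G(\beta,0)$ and $U_-=U^{-1}P_-(0)=-G(-\beta,0)$. Then
\begin{gather*}
e^{-\beta\mu qL^3/2}\det(1+e^{\beta\mu}U)=e^{W(\phi)}e^{R_\mu(\phi)},\\
e^W=\det(U|_{\Ran P_-}),\qquad e^{R_\mu}=\det(1+e^{\beta\mu}U_+)\det(1+e^{-\beta\mu}U_-).
\end{gather*}
For real $\phi$, [A1] gives $SUS^{-1}=(U^*)^{-1}$, so $SU_+S^{-1}=U_-^*$. Hence $R_0$ is real and $\det(U|_{\Ran P_+})=1/\overline{e^{W}}$. If $\av\phi=0$ then $\det U=1$, so $e^W$ is real. By continuity it is positive, and we take $W$ real.

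\emph{The dielectric part.} For a vector field $E$, let $\phi_x[E](y,t)$ be the sum of $E(\cdot,t)$ along a shortest path from $x$ to $y$. The path runs along the three axes in turn and is chosen in a translation invariant way. Let
\[
\cD=\{E:\|\Im\phi_x[E]\|_\infty<m/2\text{ for all }x\}.
\]
This set is convex and invariant under adding real fields. It contains $\n\phi$ if $\|\Im\phi\|_\infty\le m/5$.

\begin{lemma}\label{W}
There is a translation invariant functional $\cW(E)=\int_0^\beta\sum_xw_{(x,t)}(E)\,dt$, analytic on $\cD$ and real on real fields, such that $W(\phi)-\cW(\n\phi)$ is constant on real $\phi$ with $\av\phi=0$. On $\cD$,
\begin{equation}\label{Wker}
|w_X|\le C,\qquad|\cW^{(j)}(E;X_1,\dots,X_j)|\le Ce^{-c\operatorname{diam}\{X_1,\dots,X_j\}}\quad(1\le j\le4).
\end{equation}
If two systems carry real fields that coincide within distance $r$ of $X$, their $w_X$ differ by $O(e^{-cr})$.
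\end{lemma}
\begin{proof}
Along the path $h_\sigma$,
\[
\partial_\sigma\log\det(U|_{\Ran P_-})=\Tr(P_-U^{-1}\partial_\sigma U)=-\int_0^\beta\Tr\big[(h-mJ)P_-(t)\big]dt .
\]
At $\sigma=0$ the determinant equals $e^{\beta mqL^3/2}$ if $\av\phi=0$. So $W=\beta mqL^3/2+\int\tilde w_X\,dX$, where
\[
\tilde w_{(x,t)}(\phi)=-\int_0^1\tr\big[(h-mJ)P_-(t)\big](x,x)\,d\sigma .
\]
The projections $P_\pm(t)$ do not change when a function of $t$ alone is added to $\phi$, and $\phi_x[\n\phi]=\phi-\phi(x,\cdot)$. We may therefore take
\[
w_X(E)=\tfrac12\Big(\tilde w_X(\phi_x[E])+\overline{\tilde w_X(\phi_x[\bar E])}\Big).
\]
A bond at distance $d$ from $x$ lies only on paths to points at distance at least $d$. So \eqref{der} gives \eqref{Wker}. The last claim follows from \eqref{geom}.
\end{proof}

\emph{The carrier part.} Put $z_0=e^{-m\beta}$, $z_x^\pm=\tr U_\pm(x,x)$ and $\Theta(x)=\int_0^\beta\phi(x,t)dt$. Adding a function $a(t)$ to $\phi$ multiplies $z_x^\pm$ by $\exp(\pm i\int_0^\beta a)$. For real $\phi$ we have $z^-_x=\overline{z_x^+}$. Suppose that $\beta\|\Im\phi\|_\infty$ and $\beta|\mu|$ are bounded. Then $\|U_\pm\|\le Cz_0$, so
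\begin{equation}\label{R}
R_\mu=\sum_x(e^{\beta\mu}z_x^++e^{-\beta\mu}z_x^-)+O(L^3z_0^2).
\end{equation}
Moreover, Lemma \ref{green} with $\theta=2/\beta$ gives
\begin{equation}\label{zder}
|\partial_{g_1}\cdots\partial_{g_j}z_x^\pm|\le Cz_0\prod_{l=1}^j\int_0^\beta\sum_ye^{-|y-x|/\beta}|g_l(y,t)|\,dt\qquad(j=0,1,2).
\end{equation}
Indeed, every chain of Green functions that appears spans a time at least $\beta$, and excursions outside this time interval are exponentially damped. The constants in \eqref{R} and \eqref{zder} depend on the two assumed bounds.

\subsection{Langevin dynamics}
Consider a probability measure with density proportional to $e^{\cV}$ with respect to a Gaussian of covariance at most $\lam$, where $\cV$ is real and $\|\cV''\|\le1/(2\lam)$. By the Brascamp--Lieb inequality and Herbst's argument \cite{BL,Led}, every real $K$-Lipschitz function $O$ satisfies
\begin{equation}\label{BL}
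\Var O\le2\lam K^2,\qquad\E e^{O-\E O}\le e^{\lam K^2}.
\end{equation}
By Gaussian concentration \cite{Led}, the same bounds with $2\lam$ replaced by $1$ hold for functions of a Brownian path that are $K$-Lipschitz in the Cameron--Martin directions.

Let $B_s$, $s\in\R$, be a Brownian motion in the space of real vector fields. Put
\[
\eta_s=\sqrt{2\lam}\int_{-\infty}^se^{s'-s}\cP\,dB_{s'},\qquad(\cR g)_s=\int_{-\infty}^se^{s'-s}g_{s'}\,ds'.
\]
For a deterministic vector field $f$, let $E^f$ solve
\begin{equation}\label{lang}
E^f=f+\eta+\lam\cR\cP\,\cW'(E^f),
\end{equation}
with $E^f-\eta$ bounded in $s$. Random variables built from $E^f$ are evaluated at $s=0$. If $f$ is a gradient, we write $E^f=\n\phi^f$ with $\av\phi^f=0$, and $\Theta^f=\int_0^\beta\phi^fdt$. We use the norms
\[
|g|_p=\sup_{s,t}(\av|g|^p)^{1/p}.
\]
Let $\cL=(1-\lam\cR\cP\,\cW''(E^0))^{-1}$ and $Z_*=\E e^{W(\phi)}$, with $\phi$ Gaussian as in \eqref{Z}.

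\begin{lemma}\label{lem-lang}
Let $f$ be real, or a complex gradient with $L|f|_4\le c_0$, where $c_0=c_0(h)>0$. Then $E^f$ exists, and the following hold.
\begin{itemize}
\item[(a)] For real $f$, the law of $E^f$ has density proportional to $e^{\cW}$ with respect to the Gaussian of mean $f$ and covariance $\lam\cP$.
\item[(b)] We have $|\cL g|_p\le2|g|_p$ for $p=2,4$, and
\[
|E^f-E^0|_4\le2|f|_4,\qquad|E^f-E^0-\cL f|_2\le C|f|_4^2.
\]
For gradients, $\|\phi^f-\phi^0\|_\infty\le CL|f|_4$.
\item[(c)] As functions of $B$ with values in the norm $\|\cdot\|$, the fields $E^0$ and $E^f-E^0$ have Lipschitz constants at most $C$ and $CL^{3/4}|f|_4$, respectively.
\item[(d)] For gradients with $L|f|_4\le c_0$, put $\Xi(f)=\lam^{-1}\int_0^1(f,\E E^{\theta f})d\theta$. Then for all complex $\ka,\mu$,
\begin{equation}\label{shift}
Z(\ka,\mu)=Z_*e^{\Xi(f)}\,\E\exp\big[R_\mu(\phi^f)-i(\ka,\phi^f)-\lam^{-1}(f,E^f)\big].
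\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{Wker} and the Calder\'on--Zygmund inequality, $\lam\cR\cP\,\cW''(E)$ has norm at most $C\lam\le1/2$ for $E\in\cD$, in each of the norms $|\cdot|_2$, $|\cdot|_4$ and $\sup_s\|\cdot\|$. For real $f$, \eqref{lang} is thus solved by contraction. The solution is the stationary solution of
\[
dE=(f-E+\lam\cP\,\cW'(E))\,ds+\sqrt{2\lam}\,\cP\,dB,
\]
which gives (a). The difference $F=E^f-E^0$ solves
\begin{equation}\label{diff}
F=f+\lam\cR\cP\big(\cW'(E^0+F)-\cW'(E^0)\big).
\end{equation}
For complex $f$ we solve \eqref{diff} by contraction in the ball of gradients with $L|F|_4\le2c_0$. By Morrey's inequality, the potential of such an $F$ is bounded by $CL|F|_4\le m/5$. So $E^0+F\in\cD$ for \emph{every} realization of $B$, and the solution is analytic in $f$. The Taylor remainder in \eqref{diff} is $O(|F|_4^2)$ in $|\cdot|_2$. This proves (b).

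A Cameron--Martin shift of norm one changes $\eta$ by at most $\sqrt\lam$ in $\sup_s\|\cdot\|$, hence $E^0$ by at most $C$. In \eqref{diff} this produces a source bounded, through $\cW'''$, by $C|F|_\infty\le CL^{3/4}|F|_4$. This proves (c).

For real gradients, (a) says that the law of $E^f$ is that of $E^0$ tilted by $e^{(f,E)/\lam}$. Therefore
\[
\E\big[O(E^0)e^{(f,E^0)/\lam}\big]=e^{\Xi(f)}\E\,O(E^f).
\]
If $O$ is analytic for $\|\Im\phi\|_\infty<m/2$ and grows at most exponentially, both sides are analytic in $f$. So the identity holds for complex $f$. Taking for $O$ the exponential in \eqref{shift} gives (d).
\end{proof}

\section{Dielectric response: proofs of Theorems \ref{main} and \ref{zero}}
We use three propositions. For $\psi:\Lambda\to\C$ let $[\psi]=\sum_k(L|k|)^2|\hat\psi(k)|$, where $k$ ranges over the dual lattice in $(-\pi,\pi]^3$.

\begin{proposition}\label{eps}
There are a real symmetric matrix $\epsilon=1+\lam\chi+O(\lam^2)$, a sequence $\tau\to0$ and $c_1>0$ with the following property. If $[\psi]\le c_1$ and $f=\cP\epsilon\n\psi$, then $L|f|_4\le C[\psi]\le c_0$ and
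\[
L\,|\E E^f-\n\psi|_2\le o(1)[\psi],\qquad\Xi(f)=\frac\beta{2\lam}\lan\n\psi,\epsilon\n\psi\ran+o(1)\,\beta L[\psi]^2 .
\]
Here $o(1)\to0$ uniformly in $\psi$ as $L,\beta\to\infty$ and $\tau\to0$ along this sequence.
\end{proposition}

From now on $\tau$ belongs to this sequence. Let $n_L=\E z_x^+(\phi^0)$.

\begin{proposition}\label{carr}
The bounds \eqref{nbounds} hold. As $\beta\to\infty$, we have $n_L/n(\beta)\to1$, uniformly in $L\ge L_\beta$ and in $\tau\le\tau_0(\beta)$.
\end{proposition}

These statements contain parts (2) and (3) of Theorem \ref{main}. In the regime \eqref{regime}, with $\lam$ small and $\beta$ large, they give
\begin{equation}\label{scales}
\beta\le C\log L,\qquad L\ge L_\beta,\qquad z_0\le L^{-2+1/9},\qquad2n_LL^3=(\nu+o(1))N,
\end{equation}
where $N=L/(\lam\beta)$. Let $A$ denote averaging over the centred cube of radius $r=\lfloor L^{1/2}\rfloor$, and put $\xi=A\Theta^0$. Since $\E\Theta^0=0$, \eqref{sob} and \eqref{BL} give
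\begin{equation}\label{xi}
\E\xi(x)^2\le C\beta/r,\qquad(\av|\Theta|^2)^{1/2}\le CN^{-1/2}\|\n\phi\|\quad\text{if }\av\phi=0 .
\end{equation}

\begin{proposition}\label{nonlin}
Assume \eqref{regime}. Let $u$ range over a bounded subset of $C^6(\T^3;\C)$, and put $u_0=\int u$, $\tilde u=u-u_0$, $\mu=u_0/\beta$, $\psi=-i\tilde u_L/\beta$ and $f=\cP\epsilon\n\psi$. Then $|R_\mu(\phi^f)|\le CL^{10/9}$. Outside an event of probability at most $e^{-L^{5/4}}$,
\[
\av|\Theta^f-\Theta^0+i\tilde u_L|^2=o(1),\qquad R_\mu(\phi^f)=N\nu\av\cosh(u_L+i\xi)+o(N),
\]
with errors that are deterministic and uniform in $u$.
\end{proposition}

\subsection{Upper bound on the partition function}
For real $\ka\in C^\infty(\T^3)$ and $u_0\in\R$ define
\begin{align*}
\cG_L(\ka,u_0)&=N^{-1}\log\big[Z(\km,u_0/\beta)/Z(0,0)\big],\\
\cG(\ka,u_0)&=\min_{\int u=u_0}\int_{\T^3}\Big(\tfrac12\n u\cdot\epsilon\n u+\nu(\cosh u-1)-\ka\,(u-u_0)\Big).
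\end{align*}
We will show that $\cG_L\to\cG$. The minimizer is smooth and is characterized by
\begin{equation}\label{EL}
-\n\cdot\epsilon\n u+\nu\sinh u=\ka+\text{const},\qquad\textstyle\int u=u_0 .
\end{equation}
The linearization of \eqref{EL} is positive. By the implicit function theorem, the solution with data $(\zeta\ka,\zeta u_0)$ extends analytically to $\zeta$ in a complex neighbourhood $\mathcal U$ of $[0,1]$, and so does $\cG(\zeta):=\cG(\zeta\ka,\zeta u_0)$. Shrinking $\mathcal U$, we can keep $u$ bounded in $C^6$ and make $\|\Im u\|_\infty$ as small as we wish. We claim that, uniformly on $\mathcal U$,
\begin{equation}\label{upper}
g_*(\zeta):=N^{-1}\log\big|Z(\zeta\km,\zeta u_0/\beta)/Z(0,0)\big|\le\Re\cG(\zeta)+o(1).
\end{equation}

Absorb $\zeta$ into $\ka$ and $u_0$, let $u$ solve \eqref{EL}, and apply \eqref{shift} with $f$ as in Proposition \ref{nonlin}. By Proposition \ref{eps}, $\Xi(f)=-\frac N2\int\n u\cdot\epsilon\n u+o(N)$. Since $\av\Theta=0$, equation \eqref{EL} gives
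\[
-i(\km,\phi)-\lam^{-1}(f,\n\phi)=-iN\av(g\Theta),\qquad g=\nu\sinh u_L+O(1/L).
\]
Testing \eqref{EL} with $\tilde u$ gives $\int\n u\cdot\epsilon\n u+\nu\int\tilde u\sinh u=\int\ka\tilde u$. Hence, outside the exceptional event, $\Xi(f)$ plus the exponent in \eqref{shift} equals
\begin{equation}\label{expo}
N(\cG+\nu)+N\nu\av\big[\cosh(u_L+i\xi)-\cosh u_L-i\xi\sinh u_L\big]-iN\av(g'\Theta^0)+o(N),
\end{equation}
where $g'=g-\nu A\sinh u_L=O(r/L)$. The square bracket equals
\[
(\cos\xi-1)\cosh u_L+i(\sin\xi-\xi)\sinh u_L,
\]
so its real part is at most $C\|\Im u\|_\infty\xi^2$.

By \eqref{xi}, $(N\av\xi^2)^{1/2}$ is a $C$-Lipschitz function of $E^0$ with second moment $o(N)$. So \eqref{BL} gives $\E e^{cN\av\xi^2}\le e^{o(N)}$ for some $c>0$. In the same way,
\begin{equation}\label{lin}
\E e^{2N|\av(g\Theta^0)|}\le C e^{CN\|g\|_\infty^2}\qquad\text{for every }g .
\end{equation}
By the Cauchy--Schwarz inequality, the two random terms in \eqref{expo} thus contribute a factor $e^{o(N)}$ if $\mathcal U$ is small. Since $\Theta^f-\Theta^0$ is bounded, \eqref{lin} also shows that the exceptional event contributes at most $Z_*\exp(CL^{10/9}-\frac12L^{5/4})$. We conclude that
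\[
|Z(\km,u_0/\beta)|\le Z_*e^{N(\Re\cG+\nu)+o(N)}.
\]
On the other hand, Jensen's inequality, \eqref{R} and \eqref{scales} give
\[
Z(0,0)\ge Z_*e^{\E R_0(\phi^0)}=Z_*e^{N\nu+o(N)}.
\]
This proves \eqref{upper}.

\subsection{Lower bound}
We now let $\tau\to0$. The partition function is entire in $\zeta$. Therefore $\Re\cG+o(1)-g_*$, with $o(1)$ from \eqref{upper}, is a nonnegative superharmonic function on $\mathcal U$. At $\zeta=0$ it equals $o(1)$. By the mean value inequality, it tends to zero in $L^1$ of a disc around $0$. Repeating this along a finite chain of discs, we find points $\zeta_L\to1$ with $g_*(\zeta_L)\to\cG(1)$.

The operator $H_{\zeta\km}$ is affine in $\zeta$, apart from the scalar $\frac12\lam\zeta^2\lan\km,v\km\ran=O(N/\beta)$. For self-adjoint $M,M'$, the Trotter formula and H\"older's inequality give $|\Tr e^{M+iM'}|\le\Tr e^M$. Hence
\[
g_*(\zeta)\le g_*(\Re\zeta)+C(\Im\zeta)^2 .
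\]
For real $\zeta$, the function $g_*(\zeta)+C\zeta^2$ is convex, bounded above near $[0,1]$, and zero at $0$. So it is Lipschitz near $1$, uniformly in $L$. It follows that $\liminf g_*(1)\ge\cG(1)$. Together with \eqref{upper}, this proves
\begin{equation}\label{free}
\cG_L(\ka,u_0)\to\cG(\ka,u_0)\qquad\text{for all real }\ka\in C^\infty(\T^3),\ u_0\in\R .
\end{equation}

\subsection{Convergence of the potential}
The function $\cG_L$ becomes jointly convex in $(\ka,u_0)$ after adding the convergent quadratic form $\frac{\beta\lam}{2N}\lan\km,v\km\ran$. So on every finite-dimensional subspace, \eqref{free} implies locally uniform convergence of the first derivatives. These are
\begin{align*}
\partial_{u_0}\cG_L&=\omega(Q)/N,&\partial_{\ka'}\cG_L&=-\av(\ka'_L\,\beta\varphi),\\
\partial_{u_0}\cG&=\nu\textstyle\int\sinh u,&\partial_{\ka'}\cG&=-\textstyle\int\ka'(u-u_0).
\end{align*}
Condition \eqref{neutral} reads $\partial_{u_0}\cG_L=\av\ka_L$, and $\cG$ is strictly convex in $u_0$. Hence $\beta\mu$ converges to the value of $u_0$ for which $\nu\int\sinh u=\int\ka$. For this value the constant in \eqref{EL} vanishes. Thus $\beta(\varphi+\mu)$ converges in distributions to the solution of \eqref{PB}.

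It remains to prove compactness. The Peierls--Bogoliubov inequality gives
\begin{equation}\label{PBog}
\log Z(\km+g,\mu)\ge\log Z(\km,\mu)-\beta\lan g,\varphi\ran-\tfrac12\beta\lam\lan g,vg\ran .
\end{equation}
For every real $g$, the left side is at most $\log(Z_*\E|e^{R_\mu(\phi^0)}|)$. By Proposition \ref{nonlin} with $\tilde u=0$, this is at most $\log Z_*+CN$. Also $\log Z(\km,\mu)\ge\log Z_*-CN$. The choice $g=\Delta\varphi/\lam$ now gives $\beta\|\n\varphi\|_{\ell^2}^2\le CN$, that is, $L^2\av|\beta\n\varphi|^2\le C$. So the convergence holds in $L^2(\T^3)$. This completes the proof of Theorem \ref{main}. \qed

\subsection{Proof of Theorem \ref{zero}}
Let $\cE(\ka)=\inf\sigma(H_\ka)$. Let $\psi$ solve $\n^*\epsilon\n\psi=-i\lam(\km-\av\km)$, and put $f=\cP\epsilon\n\psi$. Then $[\psi]\le C_\ka a_L\le c_1/2$ if $a_0$ is small. The two linear terms in \eqref{shift} cancel, and $|R_0(\phi^f)|\le CL^3e^{-m\beta/2}$. Letting $\tau\to0$ and then $\beta\to\infty$, we obtain from Proposition \ref{eps}
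\[
\frac{\lam}{a_L^2L}\big(\cE(\km)-\cE(0)\big)\to\frac12\int_{\T^3}\ka\,(-\n\cdot\epsilon\n)^{-1}\ka .
\]
The same holds for small smooth perturbations of $\ka$ with mean zero. The variational principle gives
\[
\cE(\km+g)\le\cE(\km)+\lan g,\varphi\ran+\tfrac\lam2\lan g,vg\ran .
\]
Taking $g=\pm\theta a_L\ka'_L/(\lam L^2)$ and letting $L\to\infty$ and then $\theta\to0$ proves convergence in distributions. By \eqref{shift} with $f=0$, we have $\cE(\km+g)\ge\cE(0)$ for all real $g$. The choice $g=\Delta\varphi/\lam$ gives compactness as before. \qed

\section{Analysis of the permittivity. Proof of Proposition \ref{eps}}

\subsection{Thermodynamic limit}
Let $\cV=\int\mathsf v_XdX$ be a family of real, translation invariant functionals of $E$, indexed by $(L,\beta,\tau)$. Suppose that, with constants depending only on $h$,
\begin{equation}\label{class}
|\mathsf v_X|\le C,\qquad\sum_x|\cV''(E;(x,t),(y,t'))|\le K(t-t'),\qquad\|K\|_{L^1}+\|K\|_{L^\infty}\le C .
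\end{equation}
The gradient of $E\mapsto\widehat{\cV'(E)}(k,t)$ has norm at most $CL^{-3/2}$. So in any of the measures in \eqref{BL},
\begin{equation}\label{spec}
\Var\widehat{\cV'(E)}(k,t)\le CL^{-3}.
\end{equation}
Let $p=(\beta L^3)^{-1}\log\E e^{\cV(\eta)}$.

\begin{lemma}\label{thermo}
Let $r\in\mathbb N$, and suppose that $\mathsf v_X$ changes by $O(r^{-3/2})$ when the system and the field are changed outside the box of radius $r$ around $X$. Then two systems with the same $\tau$ satisfy
\[
|p-p'|\le C\big(r^{-3/2}+r/\min(L,L',\beta,\beta')\big).
\]
If $\beta=\beta'$, it suffices that the hypothesis hold for changes in space, and $\beta,\beta'$ can be omitted from the minimum.
\end{lemma}
\begin{proof}
The operator $\cP_r=\cP(1-(1+\Delta/12)^r)$ has range $O(r)$. The symbol of $\Gamma=\cP-\cP_r^2$ vanishes at $k=0$ and lies between $0$ and $2e^{-cr|k|^2}$. Interpolate linearly between the covariances $\lam\cP$ and $\lam\cP_r^2$. The derivative of $\log\E e^{\cV}$ is
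\[
-\frac\lam2\,\E\big[\Tr(\Gamma\cV'')+(\cV',\Gamma\cV')\big],
\]
computed in the interpolated interacting measure. In this measure $\E\cV'$ is constant. By \eqref{class} and \eqref{spec}, the derivative is therefore bounded by $C\beta\sum_{k\ne0}e^{-cr|k|^2}\le C\beta L^3r^{-3/2}$.

With covariance $\lam\cP_r^2$, the field is a moving average of range $O(r)$ of independent variables. Up to $O(r^{-3/2})$, we can replace $\mathsf v_X$ by a function of the field in the box of radius $r$. Tile a large torus by copies of either system, and delete the terms within distance $Cr$ of the walls. The tiles become independent, and the pressure changes by $O(r/L+r/\beta)$. The same deletion on the small torus produces one such tile. If $\beta=\beta'$, only spatial walls are needed.
\end{proof}

Apply this to $\cV=\cW(e+\cdot)$ with a constant $e\in\R^3$, and call the pressure $p(e)$. By Lemma \ref{lem-lang}(a), $\n p(e)=\E\cW'(E^e)$, a constant field. Define $\epsilon_L$ by
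\begin{equation}\label{epsL}
(1-\epsilon_L)e=\lam\,\E\big[\cW''(E^0)\cL e\big].
\end{equation}
Lemma \ref{lem-lang}(b) gives $\lam\n p(e)=\lam\n p(0)+(1-\epsilon_L)e+O(|e|^2)$. So $\epsilon_L=1-\lam p''(0)$ is symmetric, and
\[
\lam\big(p(e)+p(-e)-2p(0)\big)=e\cdot(1-\epsilon_L)e+O(|e|^3),
\]
uniformly in $L,\beta,\tau$. By Lemma \ref{thermo}, $\epsilon_L$ converges as $L,\beta\to\infty$, uniformly in $\tau$. The limits are bounded, and we choose a sequence $\tau\to0$ along which they converge to a matrix $\epsilon$.

\subsection{Weak coupling}
\begin{lemma}\label{weak}
If $O(\phi)$ obeys the bounds \eqref{der} with $j=1,2$ for all real $\phi$, then $|\E O(\phi^0)-O(0)|\le C\lam$.
\end{lemma}
\begin{proof}
By \eqref{lang}, $\phi^0=v\n^*\eta+y$ with $y=\lam\cR v\n^*\cW'(E^0)$. By \eqref{spec},
\[
\E|y(X)|^2\le C\lam^2L^{-3}\sum_{k\ne0}|k|^{-2}\le C\lam^2 .
\]
So $y$ can be dropped. The field $v\n^*\eta$ is Gaussian with covariance $\lam v$, and $v$ has a bounded kernel. Interpolating the covariance to zero gives the claim.
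\end{proof}

We have $\cL e=e+O(\lam|e|)$. Hence \eqref{epsL} and Lemma \ref{weak} give $\epsilon_L=1+\lam\chi_L+O(\lam^2)$, where $\chi_L=-\int\cW''(0;X,Y)dY$. For time-independent $\phi$ we have $W(\phi)=-\beta\Tr[(h-i\phi)P_-]$. By second order perturbation theory, the quadratic part of this expression is
\[
-\beta\sum_{\mathsf e_a>0>\mathsf e_b}\frac{|\lan a|\,[h,\phi]\,|b\ran|^2}{(\mathsf e_a-\mathsf e_b)^3},
\]
where the sum runs over the eigenvectors of $h$ on $\Lambda$. Take $\phi=\cos(kx)$ with $Lk$ fixed, and compare with $\frac12(\n\phi,\cW''(0)\n\phi)$. As $L\to\infty$, this gives $\chi_L\to\chi$. Thus $\epsilon=1+\lam\chi+O(\lam^2)$.

\subsection{Two-scale expansion}
Let $\|g\|_*=\sup_{s,t}(\E\av|g|^2)^{1/2}$. The operator $\cL$ is also bounded in this norm. For a constant $e$ with $|e|=1$, put
\[
F=\lam\cW''(E^0)\cL e-(1-\epsilon_L)e .
\]
Then $\E F=0$ and $\cL e=e+\cR\cP F$, so $\E\cL e=e$.

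We first show that $F$ has little weight at small momenta. By linearity we can assume that $e$ is real. By Lemma \ref{lem-lang}(b), $F$ differs by $O(\theta)$ in $\|\cdot\|_*$ from the centred version of $\lam\theta^{-1}(\cW'(E^{\theta e})-\cW'(E^0))$. Let $\Pi_\varrho$ be the projection onto momenta of size at most $\varrho$, where $\varrho\ge1/L$. There are $O(\varrho^3L^3)$ of them. So \eqref{spec}, with $\theta=\varrho^{3/4}$, gives
\begin{equation}\label{low}
\|\Pi_\varrho F\|_*\le C(\varrho^{3/2}/\theta+\theta)\le C\varrho^{3/4}.
\end{equation}

Now let $k\ne0$ and suppose that $e^{ikx}e$ is a gradient. Put $f_k=\cP(e^{ikx}\epsilon_Le)$ and $g=e^{ikx}\cL e$. By \eqref{Wker}, the commutator of $\cW''$ with $e^{ikx}$ is $O(|k|)$. Therefore
\[
g-\lam\cR\cP\,\cW''(E^0)g-f_k=\cR\,[e^{ikx},\cP]F+O(|k|).
\]
The values of the symbol of $\cP$ at $k'+k$ and at $k'$ differ by $O(|k|/|k'|)$. By \eqref{low}, the right side is thus bounded in $\|\cdot\|_*$ by $C(|k|/\varrho+\varrho^{3/4})$. Choosing $\varrho=|k|^{4/7}$, applying $\cL$ and taking expectations, we get
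\[
|\E\cL f_k-e^{ikx}e|_2\le C|k|^{3/7}.
\]

Let $f=\cP\epsilon\n\psi$. Summing its Fourier series gives $L|f|_\infty\le C[\psi]$. We sum the last estimate over the modes of $\n\psi$, and use Lemma \ref{lem-lang}(b) and $\E E^0=0$, to find
\[
L\,|\E E^f-\n\psi|_2\le C\big(L^{-3/7}+|\epsilon_L-\epsilon|+[\psi]/L\big)[\psi].
\]
Applied to $\theta\psi$, $0\le\theta\le1$, this also gives the formula for $\Xi(f)$. \qed

\section{Nonlinear estimates. Proof of Proposition \ref{nonlin}}
We have $[\psi]\le C/\beta$. By Lemma \ref{lem-lang}(b),
\begin{equation}\label{path}
|E^f-E^0|_4\le C/(\beta L),\qquad\|\phi^f-\phi^0\|_\infty\le C/\beta .
\end{equation}
So \eqref{R} and \eqref{zder} apply on the segment from $\phi^0$ to $\phi^f$, and $|R_\mu(\phi^f)|\le CL^3z_0\le CL^{10/9}$.

\emph{The shift is nearly deterministic.} Let $V=\Theta^f-\Theta^0$. By \eqref{path}, $\|V\|_\infty\le C$ and $L^2\av|\n V|^2\le C$. Proposition \ref{eps} and Poincar\'e's inequality give $\av|\E V+i\tilde u_L|^2=o(1)$.

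By Lemma \ref{lem-lang}(c) and \eqref{xi}, $V$ is a $CL^{-3/4}$-Lipschitz function of $B$ in the norm $(\av|\cdot|^2)^{1/2}$. So each Fourier coefficient of $V$ has variance $O(L^{-3/2})$. Splitting the modes at $L|k|=M$ gives
\[
\E\av|V-\E V|^2\le C(M^3L^{-3/2}+M^{-2}),
\]
which is $o(1)$ if $M$ grows slowly. By Gaussian concentration, $(\av|V-\E V|^2)^{1/2}$ exceeds its mean by $L^{-1/10}$ with probability at most $e^{-cL^{13/10}}$. This proves the first estimate of the proposition. On the same event,
\begin{equation}\label{AV}
\av|A\Theta^f-\xi+i\tilde u_L|^2=o(1),\qquad\|A\Theta^f-\xi\|_\infty\le C .
\end{equation}

\emph{Averaging of the carrier term.} The a priori bound $z_0$ on $z^\pm_x$ may exceed the mean $n_L$ by a power of $L$. We therefore need a power gain. Write
\[
\sum_xz_x^+=\sum_xe^{i(A\Theta)(x)}Y_x,\qquad Y_x=e^{-i(A\Theta)(x)}(Az^+)_x .
\]
Let $K=Ae^{-|\cdot|/\beta}$. By \eqref{zder}, both $|\partial_g(Az^+)_x|$ and $|\partial_gY_x|$ are at most
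\[
Cz_0\int_0^\beta\sum_yK(y-x)|g(y,t)|\,dt .
\]
We have $\|K\|_{\ell^{6/5}}\le C\beta^3r^{-1/2}$. So \eqref{sob}, \eqref{BL} and \eqref{xi} give
\begin{equation}\label{Ymean}
\E|Y_x(\phi^0)-n_L|\le\big(\Var(Az^+)_x\big)^{1/2}+Cz_0\E|\xi(x)|\le Cz_0\beta^4L^{-1/4}.
\end{equation}

The quantity $Y_x$ does not change when a function of $t$ is added to $\phi$. In the bound on $\partial_gY_x$ we may thus replace $g(y,t)$ by $g(y,t)-g(x,t)$. Since $\sum_yK(y)|y|\le C\beta^3r$, we obtain
\begin{equation}\label{Ylip}
\sum_x|\partial_gY_x|\le Cz_0\beta^3r\int_0^\beta\sum_x|\n g|\,dt .
\end{equation}
This has two consequences. First, by \eqref{path},
\[
\sum_x|Y_x(\phi^f)-Y_x(\phi^0)|\le Cz_0\beta^3L^{5/2}.
\]
Second, $\sum_x|Y_x(\phi^0)-n_L|$ is a $Cz_0\beta^4L^2$-Lipschitz function of $E^0$. By \eqref{BL}, it exceeds its mean by $z_0L^{11/4}$ with probability at most $\exp(-cL^{3/2}\beta^{-8})$. Outside this event, \eqref{Ymean} and \eqref{scales} give
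\[
\sum_x|Y_x(\phi^f)-n_L|\le Cz_0\beta^4L^{11/4}=o(N).
\]
Combining this with \eqref{AV} and \eqref{scales}, we find
\[
e^{\beta\mu}\sum_xz_x^+(\phi^f)=\tfrac12N\nu\av e^{u_L+i\xi}+o(N).
\]
The same argument applies to $z^-$, with the opposite sign in the exponent. Now \eqref{R} completes the proof. \qed

\appendix
\section{Bounds on the carrier density. Proof of Proposition \ref{carr}}

\subsection{Small tori}
Let $\ka=0$, $\mu=0$ and $L^3z_0\le1$. We claim that there is $\gamma=\gamma(h)\in(0,m]$ with the following property. For monomials $M,M'$ in the components of $c,c^*$, and $0\le t\le\beta/2$,
\begin{equation}\label{clus}
\big|Z^{-1}\Tr(e^{-(\beta-t)H}Me^{-tH}M')-\omega(M)\omega(M')\big|\le C(e^{-\gamma t}+L^3z_0),
\end{equation}
where $C$ depends only on $h$ and on the degrees.

Insert $M$ and $M'$ into the time-sliced trace. For fixed $\phi$, Wick's theorem applies with the contraction $\sum_{l\in\Z}(-1)^lG(t+l\beta,t')$. The contractions between $M$ and $M'$ are $O(e^{-mt})$. The others are given by $P_\pm$ up to $O(z_0)$. Also $R_0=O(L^3z_0)$. Up to these errors, the left side of \eqref{clus} is the modulus of the covariance of $O(\phi^0)$ and $O'(\phi^0)$, where $O$ and $O'$ are polynomials in the entries of $P_\pm(t)$ and $P_\pm(0)$, respectively. By Lemma \ref{green} and \eqref{sob},
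\[
|\partial_gO|\le C\int e^{-c|t-t'|}\|\n g(t')\|_{\ell^2}\,dt'\qquad\text{if }\av g=0 .
\]
Let $d_t$ be the distance to $t$ on the time circle. The operator $\cP$ acts at fixed time. So for small $\gamma$, the contraction in \eqref{lang} also holds in $L^2$ with the weight $e^{-\gamma d_t}$. It follows that the derivative of $O$ with respect to the noise satisfies $\|e^{\gamma d_t}DO\|\le C$, and likewise $\|e^{\gamma d_0}DO'\|\le C$. The Gaussian covariance identity \cite{BGH} expresses the covariance as an average of scalar products of $DO$ and $DO'$, evaluated on two correlated copies of the noise. Each of these is $O(e^{-\gamma t})$. This proves \eqref{clus}.

By linearity, \eqref{clus} holds for all operators $M,M'$, with a constant that depends on $L,M,M'$. Let $\beta\to\infty$ and then $t\to\infty$. If $\Psi\perp\Psi'$ were two ground states, the choice $M'=M^*=|\Psi'\ran\lan\Psi|$ would give a contradiction. So $H$ has a unique ground state $\Psi$.

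Next, $H$ is a sum of $O(L^6)$ monomials of degree at most four with bounded coefficients. Taking $t=\beta/2$ in \eqref{clus} gives
\[
\partial_\beta^2\log Z=\omega(H^2)-\omega(H)^2\le CL^{15}e^{-\gamma\beta/2}.
\]
We fix $\alpha=\gamma/40$. Integrating twice from $\beta$ to $\infty$, we find
\begin{equation}\label{Zsmall}
Z=e^{-\beta\cE(0)}\big(1+O(e^{-\alpha\beta})\big)\qquad\text{for }L=L_\beta .
\end{equation}

\subsection{Proof of \eqref{nbounds}}
Let $L=L_\beta$. By \eqref{R}, for real $\theta$,
\[
Z(0,i\theta/\beta)=Z_*\big(1+L^3(n_Le^{i\theta}+\bar n_Le^{-i\theta})+O(L^6z_0^2)\big).
\]
As $\tau\to0$, the Fourier coefficients in $\theta$ converge to the traces of $e^{-\beta H}$ over the eigenspaces of $Q$. Together with \eqref{Zsmall}, this shows that $Q\Psi=0$ and that, for $\tau\le\tau_0(\beta)$,
\begin{equation}\label{nn}
n(\beta)=n_{L_\beta}+O(z_0e^{-\alpha\beta}).
\end{equation}
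Since $|z_x^+|\le Cz_0$, the upper bound in \eqref{nbounds} follows.

For the lower bound, let $\mathsf e(k)$ be the lowest positive eigenvalue of $h(k)$, let $f_k$ be a corresponding normalized Bloch wave, and put $\Psi_k=c^*(f_k)\Psi$. By Wick's theorem, with $\tau\to0$ and $\beta\to\infty$ at fixed $L$, the number $\Psi_k^*e^{-(H-\cE(0))}\Psi_k$ is the limit of $\E[f_k^*G(1,0)f_k]$. The variable in brackets is a spatial average of quantities obeying \eqref{der}, and at $\phi=0$ it equals $e^{-\mathsf e(k)}$. So Lemma \ref{weak} gives
\[
\Psi_k^*e^{-(H-\cE(0))}\Psi_k\ge e^{-\mathsf e(k)}-C\lam .
\]
The vectors $\Psi_k$ have norm at most one and charge $Q=1$. Their total momenta are distinct, because $\Psi$ is an eigenvector of the translations. Hence each $k$ gives an eigenvalue of $H-\cE(0)$ below $\mathsf e(k)+C\lam$ with $Q=1$, and the eigenvectors are orthogonal. By [A3] and the Lipschitz continuity of $\mathsf e$, at least $cL^3\beta^{-3}$ momenta satisfy $\mathsf e(k)\le m+1/\beta$. This proves the lower bound.

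\subsection{Independence of the volume}
Let $L\ge L_\beta$ and $b=\lfloor L_\beta^{1/40}\rfloor$, and let $A_b$ denote averaging over the cube of radius $b$. For real vector fields define
\[
O_x(E)=z_x^+\big(\phi_x[E]-(A_b\phi_x[E])(x,\cdot)\big).
\]
On gradients, $O_x=e^{-i(A_b\Theta)(x)}z^+_x$. As in \eqref{xi}, this gives $|\E O_x(E^0)-n_L|\le Cz_0(\beta/b)^{1/2}$. By \eqref{zder}, for $j=0,1,2$,
\[
|\partial_{E_1}\cdots\partial_{E_j}O_x|\le Cz_0\prod_{l=1}^j\Big(\beta^3\int_0^\beta\sum_ye^{-c|y-x|/b}|E_l(y,t)|\,dt\Big).
\]
Let $\mathcal O$ be the real or the imaginary part of $b^{-8}z_0^{-1}\sum_xO_x$. For large $\beta$ and $|\theta|\le1$, the functional $\cV=\cW+\theta\mathcal O$ satisfies \eqref{class}, and $\|\mathcal O'\|_\infty\le C$. By \eqref{BL}, its pressure $p_L(\theta)$ has $|p_L''|\le C$. By \eqref{geom}, the spatial hypothesis of Lemma \ref{thermo} holds with $r=\lfloor L_\beta^{2/5}\rfloor$. Hence $|p_L-p_{L_\beta}|\le CL_\beta^{-3/5}$ on $[-1,1]$, and therefore
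\[
|p_L'(0)-p'_{L_\beta}(0)|\le CL_\beta^{-3/10}.
\]
Now $p_L'(0)$ is the real or imaginary part of $\E O_x/(\beta b^8z_0)$. We conclude that
\[
|n_L-n_{L_\beta}|\le Cz_0\big(\beta b^8L_\beta^{-3/10}+(\beta/b)^{1/2}\big)\le Cz_0\beta e^{-\alpha\beta/80}.
\]
If $\lam$ is so small that $C\lam<\alpha/80$ in \eqref{nbounds}, then this error and the error in \eqref{nn} are $o(n(\beta))$. This proves Proposition \ref{carr}. \qed

\begin{thebibliography}{99}
\bibitem{AD} S. Armstrong, P. Dario, Quantitative hydrodynamic limits of the Langevin dynamics for gradient interface models, arXiv:2203.14926.
\bibitem{BGH} S. Bobkov, F. G\"otze, C. Houdr\'e, On Gaussian and Bernoulli covariance representations, Bernoulli 7 (2001).
\bibitem{BL} H. Brascamp, E. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, J. Funct. Anal. 22 (1976).
\bibitem{BF} D. Brydges, P. Federbush, Debye screening, Comm. Math. Phys. 73 (1980).
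\bibitem{CL} \'E. Canc\`es, M. Lewin, The dielectric permittivity of crystals in the reduced Hartree--Fock approximation, Arch. Ration. Mech. Anal. 197 (2010).
\bibitem{CS} I. Chenn, I. M. Sigal, On derivation of the Poisson--Boltzmann equation, J. Stat. Phys. 180 (2020).
\bibitem{CoS} J. Conlon, T. Spencer, A strong central limit theorem for a class of random surfaces, Comm. Math. Phys. 325 (2014).
\bibitem{Cop} W. Coppel, \emph{Dichotomies in Stability Theory}, Lecture Notes in Math. 629, Springer, 1978.
\bibitem{DS} W. De Roeck, M. Salmhofer, Persistence of exponential decay and spectral gaps for interacting fermions, Comm. Math. Phys. 365 (2019).
\bibitem{DH} J. Dimock, T. Hurd, A renormalization group analysis of infrared QED, J. Math. Phys. 33 (1992).
\bibitem{ELu} W. E, J. Lu, The Kohn--Sham equation for deformed crystals, Mem. Amer. Math. Soc. 221 (2013).
\bibitem{FS} T. Funaki, H. Spohn, Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model, Comm. Math. Phys. 185 (1997).
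\bibitem{GK} K. Gaw\c edzki, A. Kupiainen, Block spin renormalization group for dipole gas and $(\nabla\phi)^4$, Ann. Physics 147 (1983).
\bibitem{Hir} J. Hirsch, Two-dimensional Hubbard model: numerical simulation study, Phys. Rev. B 31 (1985).
\bibitem{Ken} T. Kennedy, Mean field theory for Coulomb systems, J. Stat. Phys. 37 (1984).
\bibitem{Led} M. Ledoux, \emph{The Concentration of Measure Phenomenon}, Amer. Math. Soc., 2001.
\bibitem{Lev} A. Levitt, Screening in the finite-temperature reduced Hartree--Fock model, Arch. Ration. Mech. Anal. 238 (2020).
\bibitem{NS} A. Naddaf, T. Spencer, On homogenization and scaling limit of some gradient perturbations of a massless free field, Comm. Math. Phys. 183 (1997).
\bibitem{Par} G. Parisi, On complex probabilities, Phys. Lett. B 131 (1983).
\end{thebibliography}
\end{document}
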